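\documentclass[10pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theo}{Theorem}[section]
\newtheorem{prop}[theo]{Proposition}
\newtheorem{lemm}[theo]{Lemma}
\newtheorem{sublemma}[theo]{Sublemma}
\newtheorem{coro}[theo]{Corollary}
\newtheorem{rema}[theo]{Remark}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\A}{\mathbb{A}}
\newcommand{\CH}{{\rm CH}}
\title{Smooth Fano hypersurfaces with infinite\\ unramified cohomology}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle
\setcounter{section}{-1}

\begin{abstract}
We prove that the unramified cohomology of a smooth complex Fano hypersurface, with coefficients in $\Z/\ell$, can be infinite for any prime $\ell$. More generally, the unramified cohomology of any smooth variety embeds, with a shift of degree, in that of a smooth Fano hypersurface. For $n/2+3\leq d\leq n+1$, we also construct smooth $n$-dimensional hypersurfaces of degree $d$, defined over $\Q$, with an unramified class of order $d-1$ in every degree between $n/2+1$ and $d-2$. It follows that, in roughly half of the Fano range, the torsion order of a very general hypersurface of degree $d$ is divisible by every positive integer smaller than $d$.
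\end{abstract}

\section{Introduction}

Let $X$ be a smooth connected complex variety and let $\ell\geq2$ be an integer. The unramified cohomology of $X$ is defined by
\begin{equation}\label{defnr}
H^i_{nr}(X,\Z/\ell)={\rm Ker}\Big(H^i(\C(X),\Z/\ell)\longrightarrow\bigoplus_{D}H^{i-1}(\C(D),\Z/\ell)\Big),
\end{equation}
where $D$ runs through the prime divisors of $X$ and the map is given by the residues. By Bloch--Ogus theory \cite{BO}, an unramified class comes from a unique class in the \'etale cohomology of each local ring of $X$. It can thus be pulled back by morphisms and restricted to points. For projective $X$, these groups are stable birational invariants, and they vanish for $i>0$ when $X$ is stably rational (see \cite{CTO}, \cite{CT95}). For $i=2$ one recovers the invariant of Artin and Mumford \cite{AM}.

This paper is concerned with the following problem.

\medskip
{\bf Question.} {\it Can a smooth Fano hypersurface have nonzero unramified cohomology in degree $i\geq 3$? Are these groups at least finite?}
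\medskip

The known results are vanishing theorems. Let $X\subset\PP^{n+1}$ be smooth of degree $d\leq n+1$, with $n\geq3$. The group (\ref{defnr}) is zero for $i=1,2$ by the Lefschetz theorem. It is zero for $i\geq n$, and for $i=3$ unless $X$ is a quartic or quintic fourfold (see \cite{CTV}, \cite{CT19}). For cubic fivefolds it is zero in all positive degrees, by Fu and Tian \cite{FT}. Infinite unramified cohomology is known to occur on abelian threefolds, by the work of Schoen \cite{Schoen} and Totaro \cite{Totaro}.

Unramified classes do play a central role in the proofs that very general Fano hypersurfaces are not stably rational, due to Colliot-Th\'el\`ene and Pirutka \cite{CTP}, Schreieder \cite{Sch19}, \cite{Sch21}, Hotchkiss \cite{Hot}, and B\"ohning, von Bothmer, Pirutka and Zhang \cite{BBPZ}. In these papers, however, the class lives on a singular specialization. The method of Voisin \cite{Voi15} then shows that the smooth hypersurface has no decomposition of the diagonal, but it does not provide an unramified class on it.

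We answer the first part of the question positively for every $i\geq3$, and the second part negatively.

\subsection{Nonzero unramified classes}

Our first result gives classes in a whole range of degrees on a single hypersurface.

\begin{theo}\label{theoA} (Cf. Theorem \ref{theomain}, (ii).)
Let $n\geq3$ and $d\geq n/2+3$. There is a smooth hypersurface $X\subset\PP^{n+1}_\C$ of degree $d$, defined over $\Q$, such that $H^i_{nr}(X,\Z/(d-1))$ contains an element of order $d-1$ for every integer $i$ with
$$n/2+1\leq i\leq\min(n,d-2).$$
\end{theo}

There are thus Fano examples in every dimension $n\geq4$ and of every degree $d\geq5$. Taking $n=i+1$ and $d=i+2$, we get a Fano example for every $i\geq 3$.

\begin{rema}{\rm For $d=n+1$, the upper bound $i\leq n-1$ is optimal. For $i=3$, the bound $n\leq 2i-2$ is optimal. Our hypersurfaces are special, and we prove nothing about the unramified cohomology of the very general one. The construction also says nothing about cubics and quartics, or about the degrees $i<n/2+1$.}
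\end{rema}

\subsection{Infinite unramified cohomology}

The same construction shows that smooth Fano hypersurfaces contain the unramified cohomology of all smooth varieties.

\begin{theo}\label{theoB}
Let $T$ be a smooth connected complex variety of dimension $t$. There is an integer $e$, depending only on $T$, with the following property. If
$$r+t+1\leq n\leq 2r-2,\qquad d\geq r+e,$$
there is a smooth hypersurface $X\subset\PP^{n+1}_\C$ of degree $d$ with injective homomorphisms
$$H^j_{nr}(T,\Z/\ell)\hookrightarrow H^{r+j+1}_{nr}(X,\Z/\ell)$$
for all $j\geq0$ and all $\ell$ dividing $d-1$.
\end{theo}

For $n=2r-2$ and $r$ large, the interval $r+e\leq d\leq n+1$ is as long as we wish. For any given $T$ and $\ell$, we may therefore choose $X$ to be Fano. Taking for $T$ an abelian threefold, we get our main result.

\begin{theo}\label{theoC}
There is a constant $c$ such that, for $n/2+5\leq i\leq n$ and $d\geq i+c$, there is a smooth hypersurface $X\subset\PP^{n+1}_\C$ of degree $d$ for which $H^i_{nr}(X,\Z/\ell)$ is infinite for every prime $\ell$ dividing $d-1$.

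In particular, for any prime $\ell$, smooth Fano hypersurfaces with infinite unramified cohomology modulo $\ell$ exist in every sufficiently large dimension.
\end{theo}

\subsection{An application to very general hypersurfaces}

The {\it torsion order} ${\rm Tor}(X)$ of a Fano variety $X$ is the smallest integer $N>0$ such that $N(\Delta_X-X\times x)$, for $x$ a point of $X$, is rationally equivalent to a cycle which does not dominate the first factor. It divides the degree of any unirational parametrization. For a Fano hypersurface of degree $d$ it divides $d!$, see \cite{CL}. Lower bounds for very general hypersurfaces were obtained by Chatzistamatiou and Levine \cite{CL}, and by Schreieder \cite{Sch21}, who proved for $d\geq4$ that ${\rm Tor}(X)$ is divisible by every positive integer $m\leq d-\log_2n$. Our classes have order $d-1$, and this allows us to reach the remaining integers smaller than $d$.

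\begin{theo}\label{theoD} (Cf. Theorem \ref{theotor}.)
Let $X\subset\PP^{n+1}_\C$ be a very general hypersurface of degree $d$, where $n\geq4$ and
$$\lceil n/2\rceil+1+\log_2n\leq d\leq n+1.$$
Then ${\rm Tor}(X)$ is divisible by ${\rm lcm}(1,\ldots,d-1)$. In particular, if $d$ is not prime, the prime divisors of ${\rm Tor}(X)$ are exactly those of $d!$.
\end{theo}

All these results come from the hypersurfaces with equation
$$\sum_{i=0}^r x_iL_i^{d-1}+\sum_{0\leq i<j<k\leq r}c_{ijk}\,x_i^{d-2}x_jx_k+x_0\cdots x_r\,h=0,$$
where the $L_i$ are linear forms and the $c_{ijk}$ are constants, and from the symbol $(x_1/x_0,\ldots,x_r/x_0)$. Making a symbol unramified by means of a form which splits it is the method of Colliot-Th\'el\`ene and Ojanguren \cite{CTO}. The splitting argument that we use is a variant of Schreieder's argument for Fermat--Pfister forms \cite{Sch21}, and a term divisible by the product of the coordinates also appears in \cite{Sch19}, \cite{Sch21}. The nonvanishing is obtained by specialization, as in Gabber's appendix to \cite{CT02} and in \cite{Sch19}, \cite{Hot}. There are two new points. First, the second sum makes the hypersurface smooth up to dimension $2r-2$ and preserves the splitting property. Second, the symbol vanishes near the divisor $h=0$, so that it can be multiplied by any class ramified along that divisor.

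\section{Construction and specialization of unramified classes}

All the fields in this section contain the $\ell$-th roots of unity and an $\ell$-th root of $-1$. We fix an isomorphism $\mu_\ell\cong\Z/\ell$, and write $H^i(\cdot)$ for \'etale cohomology with coefficients in $\Z/\ell$. For $a_1,\ldots,a_i\in E^*$, we denote by $(a_1,\ldots,a_i)\in H^i(E)$ the cup-product of the Kummer classes. We have
\begin{equation}\label{steinberg}
(a,1-a)=0\quad(a\neq1),\qquad (a,a)=(a,-1)=0.
\end{equation}

The general statement is the following.

\begin{theo}\label{theomain}
Let $3\leq r\leq n\leq2r-2$ and $d\geq r+2$. Let $b\in\C[z_1,\ldots,z_{n-r}]$ be a nonzero polynomial of degree at most $d-r-2$, and let $U\subset\A^{n-r}$ be the open set $b\neq0$.

(i) There is a smooth hypersurface $X\subset\PP^{n+1}_\C$ of degree $d$ with injective homomorphisms
$$H^j_{nr}(U,\Z/\ell)\hookrightarrow H^{r+j}_{nr}(X,\Z/\ell)$$
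for all $j\geq0$ and all $\ell$ dividing $d-1$.

(ii) If $b=z_1\cdots z_q$, with $0\leq q\leq\min(n-r,d-r-2)$, there is a smooth hypersurface $X\subset\PP^{n+1}_\C$ of degree $d$, defined over $\Q$, such that $H^{r+j}_{nr}(X,\Z/(d-1))$ contains an element of order $d-1$ for $0\leq j\leq q$.
\end{theo}

We use homogeneous coordinates $x_0,\ldots,x_r,y_1,\ldots,y_{n-r},w$ on $\PP^{n+1}$, and set
$$u_i=x_i/x_0,\qquad z_a=y_a/x_0,\qquad \tilde b=x_0^{d-r-2}\,b(z).$$
Thus $\tilde b$ is a form of degree $d-r-2$. Let $B$ be the affine space of pairs $(L,c)$, where $L=(L_0,\ldots,L_r)$ is a tuple of linear forms in all the coordinates and $c=(c_{ijk})_{0\leq i<j<k\leq r}$ is a family of scalars. We put
\begin{eqnarray}
\Phi_{L,c}&=&\sum_{i=0}^r x_iL_i^{d-1}+\sum_{0\leq i<j<k\leq r}c_{ijk}\,x_i^{d-2}x_jx_k,\label{eqPhi}\\
F_{L,c}&=&\Phi_{L,c}+x_0\cdots x_r\,\tilde b\,w,\label{eqF}
\end{eqnarray}
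and denote by $X_{L,c}$ the hypersurface $F_{L,c}=0$. Finally, let
$$\alpha=(u_1,\ldots,u_r).$$

\begin{proof}[Proof of Theorem \ref{theomain}]
We need the following two lemmas, which are proved after the theorem.

\begin{lemm}\label{lesmooth}
For $(L,c)$ in a dense Zariski open subset of $B$, the hypersurface $X_{L,c}$ is smooth.
\end{lemm}

\begin{lemm}\label{lesymbol}
Let $\Omega$ be an algebraically closed field of characteristic $0$, let $E$ be an extension of $\Omega$, and let $\ell$ divide $d-1$. Let $s\geq2$, $x_0,\ldots,x_s\in E^*$, $L_0,\ldots,L_s\in E$ and $c_{ijk}\in\Omega^*$. If
$$\sum_{i=0}^s x_iL_i^{d-1}+\sum_{0\leq i<j<k\leq s}c_{ijk}\,x_i^{d-2}x_jx_k=0,$$
then $(x_1/x_0,\ldots,x_s/x_0)=0$ in $H^s(E)$.
\end{lemm}

We first use Lemma \ref{lesymbol} to produce unramified classes.

\begin{prop}\label{propnr}
Let $\Omega\supset\C$ be algebraically closed, let $\ell$ divide $d-1$, and let $(L,c)\in B(\Omega)$. Assume that $X=X_{L,c}$ is smooth and that all the $c_{ijk}$ are nonzero.

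(a) For any prime divisor $D\subset X$ on which $x_0\cdots x_r\tilde b$ vanishes, the class $\alpha$ vanishes over the completion of $\Omega(X)$ along $D$.

(b) For any $\gamma\in H^j_{nr}(U,\Z/\ell)$, the class $\alpha\cup z^*\gamma$ belongs to $H^{r+j}_{nr}(X,\Z/\ell)$. Here $z:X\setminus\{x_0\tilde b=0\}\rightarrow U$ is the morphism given by the $z_a$.
\end{prop}

\begin{proof}
The hypersurface $X$ is integral and is not a cone, so that $x_0\cdots x_r\tilde b$ does not vanish identically on it. As it is smooth of dimension $n\geq3$, it contains no linear space of dimension $n-1$. Hence at most one of the $x_i$ vanishes on a given prime divisor $D$. We will use the isomorphism
\begin{equation}\label{eqhensel}
H^*(\widehat{\mathcal O}_{X,D})\cong H^*(\Omega(D)).
\end{equation}

(a) Assume first that no $x_i$ vanishes on $D$. Then $\tilde b$ vanishes on $D$, and so does $\Phi_{L,c}$ by (\ref{eqF}). The class $\alpha$ is a symbol of units at $D$, and its restriction to $\Omega(D)$ is zero by Lemma \ref{lesymbol} with $s=r$. We conclude by (\ref{eqhensel}).

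Assume now that $x_m$ vanishes on $D$, and let $a$ be the smallest index different from $m$. By (\ref{steinberg}), symbols are multilinear and alternating. Up to sign, $\alpha$ is therefore the symbol of any basis of the lattice of Laurent monomials of degree $0$ in $x_0,\ldots,x_r$. In particular,
$$\alpha=\pm(x_m/x_a)\cup\alpha',$$
where $\alpha'$ is the symbol of the $x_i/x_a$, $i\neq a,m$, which are units at $D$. On $D$, the equation $F_{L,c}=0$ says that the sum of the terms of (\ref{eqPhi}) whose indices are all different from $m$ is zero. Lemma \ref{lesymbol} applies to this relation, with $s=r-1\geq2$, and shows that $\alpha'$ restricts to zero on $\Omega(D)$. By (\ref{eqhensel}), $\alpha'$ vanishes over the completion, hence so does $\alpha$.

(b) Residues can be computed over the completion. By (a), the class $\alpha\cup z^*\gamma$ thus has no residue along the divisors on which $x_0\cdots x_r\tilde b$ vanishes. Along any other prime divisor $D$, the $u_i$ are units and the morphism $z$ is defined, so that both $\alpha$ and $z^*\gamma$ come from $H^*(\mathcal O_{X,D})$.
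\end{proof}

It remains to choose $(L,c)$ so that these classes are nonzero. We use the following form of Gabber's specialization argument.

\begin{lemm}\label{lespec}
Let $R$ be a discrete valuation ring containing $\mu_\ell$, with fraction field $K$ of characteristic $0$ and algebraically closed residue field $k$ in which $\ell$ is invertible. Let $\mathcal V$ be a flat $R$-scheme of finite type with geometrically integral generic fiber $V$, and with smooth integral special fiber $Y$. If $\xi\in H^i(\mathcal O_{\mathcal V,Y})$ has nonzero image in $H^i(k(Y))$, it has nonzero image in $H^i(\overline K(V))$.
\end{lemm}

\begin{proof}
Otherwise $\xi$ vanishes in $H^i(K'(V))$ for some finite extension $K'$ of $K$. Let $R'$ be a discrete valuation ring of $K'$ dominating $R$, with uniformizer $\pi$. Its residue field is $k$. The scheme $\mathcal V_{R'}$ is smooth over $R'$ along $Y$. Its local ring at the generic point of $Y$ is thus a discrete valuation ring with uniformizer $\pi$, fraction field $K'(V)$ and residue field $k(Y)$. The residue of $(\pi)\cup\xi=0$ is, up to sign, the image of $\xi$ in $H^i(k(Y))$. This is a contradiction.
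\end{proof}

Let $o\in B$ be the point given by $L_0=x_0$, $L_1=\cdots=L_r=0$, $c=0$. In the chart $x_0=1$, the hypersurface $X_o$ has equation
\begin{equation}\label{eqY}
Y:\quad 1+u_1\cdots u_r\,b(z)\,w=0.
\end{equation}
Solving for $w$, we find $Y\cong\mathbb G_m^r\times U$, with coordinates $(u,z)$. For $\gamma\in H^j(\C(z))$, the iterated residue of $\alpha\cup\gamma$ along $u_1=0,\ldots,u_r=0$ is $\pm\gamma$. It follows that
\begin{equation}\label{eqinj}
H^j(\C(z))\rightarrow H^{r+j}(\C(Y)),\qquad\gamma\mapsto\alpha\cup\gamma,
\end{equation}
is injective.

\medskip
(i) By Lemma \ref{lesmooth}, there is a line $\A^1_\tau\subset B$, passing through $o$ for $\tau=0$, whose general point gives a smooth hypersurface with all $c_{ijk}\neq0$. Let $R=\C[\tau]_{(\tau)}$ and $\Omega=\overline{\C(\tau)}$. Let $X$ be the resulting smooth hypersurface over $\Omega$, and let $\mathcal V\subset\A^{n+1}_R$ be the chart $x_0=1$ of the family. Its special fiber is $Y$. The $z_a$ are algebraically independent on $Y$, so that $\C(z)\subset\mathcal O_{\mathcal V,Y}$, and the $u_i$ are units in this ring. For $\gamma\in H^j_{nr}(U,\Z/\ell)$, the class $\alpha\cup z^*\gamma$ thus comes from $H^{r+j}(\mathcal O_{\mathcal V,Y})$. If $\gamma\neq0$, it is nonzero in $H^{r+j}(\Omega(X))$ by (\ref{eqinj}) and Lemma \ref{lespec}. It is unramified by Proposition \ref{propnr}. This proves (i) over $\Omega$, and we get a complex hypersurface by choosing an isomorphism of fields $\Omega\cong\C$.

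\medskip
(ii) Let $\ell=d-1$ and let $p$ be a prime not dividing $\ell$. The integral points of $B$ which are congruent to $o$ modulo $p$ are Zariski dense. By Lemma \ref{lesmooth}, one of them gives a smooth hypersurface $X$ over $\Q$ with all $c_{ijk}\neq0$. For $0\leq j\leq q$, the symbol $(z_1,\ldots,z_j)$ is unramified on $U$. Hence
$$\xi_j=(u_1,\ldots,u_r,z_1,\ldots,z_j)$$
is unramified on $X_\C$, by Proposition \ref{propnr}.

Let $R$ be the ring of integers of the maximal unramified extension of $\Q_p$, where we choose $p$ odd. The chart $x_0=1$ of $X$ over $R$ has as special fiber the variety (\ref{eqY}) over $\overline{\mathbb F}_p$. There $\xi_j$ is a symbol of independent variables, and has order $\ell$ by iterated residues. Applying Lemma \ref{lespec} to the multiples of $\xi_j$, we find that $\xi_j$ has order $\ell$ over $\overline{\Q}_p(X)$. As $\overline{\Q}_p\cong\C$, it has order $\ell$ over $\C(X)$.
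\end{proof}

\begin{proof}[Proof of Lemma \ref{lesmooth}]
Let $\mathcal X\subset B\times\PP^{n+1}$ be the hypersurface defined by (\ref{eqF}), and let $\Sigma$ be its singular locus. We show that $\dim\Sigma<\dim B$. Then $\mathcal X$ is smooth above a dense open subset of $B$, and the lemma follows from generic smoothness.

Let $(L,c,P)\in\Sigma$, and choose a vector representing $P$. Differentiating with respect to $c_{ijk}$, we get
$$(x_i^{d-2}x_jx_k)(P)=0\quad\text{for all }i<j<k.$$
So at most two of $x_0(P),\ldots,x_r(P)$ are nonzero, and $P$ lies in a finite union of linear spaces of dimension $n-r+2$. Differentiating with respect to the coefficients of $L_i$, we get $(x_iL_i^{d-2})(P)=0$ for all $i$. Write
$$F_{L,c}=\sum_ix_iL_i^{d-1}+G_c,$$
where $G_c$ does not depend on $L$. The equations $\partial F_{L,c}/\partial x_j(P)=0$ now become
$$L_j(P)^{d-1}=-\frac{\partial G_c}{\partial x_j}(P),\qquad j=0,\ldots,r.$$
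For fixed $(c,P)$, they leave finitely many values for each $L_j(P)$, and thus impose $r+1$ independent conditions on $L$. Hence
$$\dim\Sigma\leq\dim B+(n-r+2)-(r+1)=\dim B+n-2r+1,$$
which is smaller than $\dim B$ because $n\leq2r-2$.
\end{proof}

\begin{proof}[Proof of Lemma \ref{lesymbol}]
Put $u_i=x_i/x_0$ and $\lambda_i=L_i/x_0$, so that $u_0=1$. Let $\alpha_k=(u_1,\ldots,u_k)$, with $\alpha_0=1$, and suppose that $\alpha_s\neq0$. Then all the $\alpha_k$ are nonzero. Consider the subgroups
$$G_k=\{a\in E^*,\ \alpha_k\cup(a)=0\}\subset E^*.$$
They increase with $k$. The group $G_0$ consists of the $\ell$-th powers, and $u_k\in G_k$ by (\ref{steinberg}).

\begin{sublemma}\label{subl}
Let $0\leq k\leq s$ and $\epsilon=\pm1$. Let $A_0\in G_0\cup\{0\}$ and $A_i\in G_{i-1}\cup\{0\}$ for $1\leq i\leq k$. If the $A_i$ are not all zero, then $\sum_{i=0}^ku_i^\epsilon A_i$ is nonzero and belongs to $G_k$.
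\end{sublemma}

\begin{proof}
We argue by induction on $k$, the case $k=0$ being clear. By induction, $A=\sum_{i<k}u_i^\epsilon A_i$ belongs to $G_{k-1}$, unless $A_0=\cdots=A_{k-1}=0$. The statement is thus clear if $A=0$ or $A_k=0$. Otherwise, let $v=-u_k^\epsilon A_k/A$. As $-A_k/A\in G_{k-1}$, we have
$$\alpha_{k-1}\cup(v)=\epsilon\,\alpha_k\neq0.$$
Hence $v\neq1$, and
$$\alpha_k\cup(1-v)=\epsilon\,\alpha_{k-1}\cup(v,1-v)=0.$$
So $A+u_k^\epsilon A_k=A(1-v)$ belongs to $G_k$.
\end{proof}

We apply the sublemma three times. For $1\leq j<k\leq s$, let
$$C_{jk}=\sum_{i=0}^{j-1}u_i^{-1}\big(c_{ijk}u_i^{d-1}\big).$$
The elements $c_{ijk}u_i^{d-1}$ are nonzero $\ell$-th powers, so that $C_{jk}\in G_{j-1}$. Next, for $0\leq k\leq s$, let
$$B_k=\lambda_k^{d-1}+\sum_{j=1}^{k-1}u_jC_{jk}.$$
Then $B_0,B_1\in G_0\cup\{0\}$, and $B_k\in G_{k-1}$ for $k\geq2$. In particular $B_s\neq0$, and a last application gives $\sum_{k=0}^su_kB_k\neq0$. But this sum is the left hand side of the relation in the lemma, divided by $x_0^d$. This contradiction shows that $\alpha_s=0$.
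\end{proof}

Theorem \ref{theoA} is Theorem \ref{theomain}, (ii), with $r=\lceil n/2\rceil+1$ and $q=\min(n,d-2)-r$. To deduce Theorem \ref{theoB} from (i), we transfer the unramified cohomology of $T$ to an open subset of an affine space.

\begin{lemm}\label{letransfer}
Let $T$ be a smooth connected complex variety of dimension $t$. There is a nonzero polynomial $b\in\C[z_1,\ldots,z_{t+1}]$ such that, for all $j$ and $\ell$, the group $H^j_{nr}(T,\Z/\ell)$ embeds in $H^{j+1}_{nr}(W,\Z/\ell)$, where $W\subset\A^{t+1}$ is the open set $b\neq0$.
\end{lemm}

\begin{proof}
Write $\C(T)=K(\phi)$, where $K=\C(z_1,\ldots,z_t)$ and $\phi$ is algebraic over $K$. Let $\mu\in K[z_{t+1}]$ be the minimal polynomial of $\phi$. There is a principal open set $V\subset\A^t$ such that this field extension comes from a finite \'etale morphism $T^0\rightarrow V$, where $T^0\subset T$ is an open set on which $\phi$ is regular. Let $W\subset V\times\A^1$ be the open set $\mu\neq0$, which is principal in $\A^{t+1}$. For $\gamma\in H^j_{nr}(T,\Z/\ell)$, put
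$$\gamma'={\rm cores}_{\C(T)(z_{t+1})/K(z_{t+1})}\big((z_{t+1}-\phi)\cup\gamma\big).$$
The norm of $z_{t+1}-\phi$ is $\mu$, so this function is invertible on the inverse image of $W$ in $T^0\times\A^1$. As corestriction commutes with residues, $\gamma'$ is unramified on $W$.

Consider now the place $\mu=0$ of $K(z_{t+1})$, whose residue field is $\C(T)$. Among the places of $\C(T)(z_{t+1})$ above it, the class $(z_{t+1}-\phi)\cup\gamma$ can be ramified only at $z_{t+1}=\phi$. This place also has residue field $\C(T)$, and the residue there is $\pm\gamma$. The residue of $\gamma'$ along $\mu=0$ is thus $\pm\gamma$, and $\gamma\mapsto\gamma'$ is injective.
\end{proof}

\begin{proof}[Proof of Theorem \ref{theoB}]
Let $b$ and $W$ be as in Lemma \ref{letransfer}, and put $e=\deg b+2$. The inequalities $r+t+1\leq n\leq2r-2$ imply $r\geq3$. We apply Theorem \ref{theomain}, (i), to $b$, seen as a polynomial in $n-r$ variables. Then $U=W\times\A^{n-r-t-1}$, and we get injections
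$$H^j_{nr}(T,\Z/\ell)\hookrightarrow H^{j+1}_{nr}(W,\Z/\ell)\hookrightarrow H^{j+1}_{nr}(U,\Z/\ell)\hookrightarrow H^{r+j+1}_{nr}(X,\Z/\ell).$$
\end{proof}

\begin{proof}[Proof of Theorem \ref{theoC}]
Let $T$ be a very general principally polarized complex abelian threefold. By Totaro's theorem \cite{Totaro}, $\CH^2(T)/\ell$ is infinite for every prime $\ell$. The Bloch--Ogus exact sequence \cite{BO}
$$H^3_{nr}(T,\Z/\ell)\rightarrow\CH^2(T)/\ell\rightarrow H^4(T,\Z/\ell)$$
then shows that $H^3_{nr}(T,\Z/\ell)$ is infinite. We apply Theorem \ref{theoB} with $t=j=3$ and $r=i-4$, and take $c=e$.

For the last statement, take $i=\lceil n/2\rceil+5$. When $n$ is large, there is an integer $d\equiv1$ modulo $\ell$ with $i+c\leq d\leq n+1$.
\end{proof}

\section{Application to algebraic cycles and to torsion orders}

In degrees $3$ and $4$, Theorem \ref{theoA} can be read in terms of algebraic cycles.

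\begin{coro}
(i) There is a smooth quintic fourfold, defined over $\Q$, with an integral Hodge class of degree $4$ which has order $4$ modulo algebraic classes.

(ii) There is a smooth sextic sixfold, defined over $\Q$, whose Griffiths group of codimension $3$ cycles over $\C$ contains an element of order $5$.
\end{coro}

\begin{proof}
Both hypersurfaces are Fano, so that $\CH_0(X)=\Z$. By the Bloch--Kato conjecture, proved by Rost and Voevodsky, $H^i_{nr}(X,\Z/\ell)$ injects into $H^i_{nr}(X,\Q/\Z)$. When $\CH_0(X)=\Z$, the group $H^3_{nr}(X,\Q/\Z)$ is the quotient of the group of integral Hodge classes of degree $4$ by the algebraic classes \cite{CTV}. When moreover $H^5(X,\Z)=0$, the group $H^4_{nr}(X,\Q/\Z)$ is isomorphic to a subgroup of ${\rm Griff}^3(X)$ \cite{Voi12}. We apply Theorem \ref{theoA} with $(n,d,i)=(4,5,3)$ and $(6,6,4)$.
\end{proof}

We now turn to very general hypersurfaces.

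\begin{theo}\label{theotor}
Let $n\geq4$ and $d\leq n+1$. The torsion order of a very general hypersurface of degree $d$ in $\PP^{n+1}_\C$ is divisible by every integer $m$ with $\lceil n/2\rceil+2\leq m\leq d-1$.
\end{theo}

\begin{proof}
We use the specialization method of \cite{Voi15} and \cite{CTP}, in the form given to it by Schreieder \cite{Sch21} and Lange and Schreieder \cite{LS}.

Let $r=\lceil n/2\rceil+1$. The proof of Theorem \ref{theomain}, (ii), in degree $m+1\geq r+2$ and with $q=0$, gives a smooth complex hypersurface $Z=\{F=0\}$ of degree $m+1$ on which $\alpha\in H^r_{nr}(Z,\Z/m)$ has order $m$. Let $D=Z\cap\{x_0=0\}$.

\begin{lemm}\label{lerestr}
The restriction of $\alpha$ to every scheme point of $D$ is zero.
\end{lemm}

\begin{proof}
The Gauss map of $Z$ is finite, so the hyperplane section $D$ is integral and has only finitely many singular points. These are closed points, and the restriction to them is zero because $r>0$. By Proposition \ref{propnr}, (a), $\alpha$ vanishes over the completion of $\C(Z)$ along $D$. The cohomology of $\widehat{\mathcal O}_{Z,D}$ injects into that of its fraction field, so $\alpha$ restricts to zero at the generic point of $D$. If $P$ is a smooth scheme point of $D$, the map $H^r(\mathcal O_{D,P},\Z/m)\rightarrow H^r(\C(D),\Z/m)$ is injective by \cite{BO}. Hence $\alpha$ restricts to zero at $P$.
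\end{proof}

Let $G$ be a form of degree $d$ with indeterminate coefficients, and let $k$ be an algebraic closure of the field that they generate over $\C$. Consider the family
$$x_0^{d-m-1}F+\tau G=0$$
over $k[\tau]_{(\tau)}$. Its geometric generic fiber $X$ has algebraically independent coefficients, so that $N={\rm Tor}(X)$ is the torsion order of the very general hypersurface. Let $\mathcal V$ be the chart $x_0=1$ of the family. Its special fiber is $(Z\setminus D)_k$.

All closed points of $X$ are rationally equivalent. In the definition of $N$, we may therefore take the point $x$ in the hyperplane $x_0=0$. It follows that $N$ kills the class of the diagonal point of $X\setminus\{x_0=0\}$ in the group $\CH_0$ of this open set over the function field of $X$. This relation already holds over a finite extension of $k(\tau)$. Let $R'$ be a discrete valuation ring of this extension lying over $\tau=0$, and let $A$ be the local ring of $\mathcal V_{R'}$ at the generic point of its special fiber. It is a discrete valuation ring with residue field $K=k(Z)$. We apply Fulton's specialization map \cite[20.3]{Fulton}, which does not require properness, to $\mathcal V_A\rightarrow{\rm Spec}\,A$. Denoting by $\delta$ the diagonal point of $Z_K$, we get
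$$N\delta=0\quad\text{in }\CH_0((Z\setminus D)_K).$$
By the localization exact sequence, $N\delta$ is rationally equivalent on $Z_K$ to a $0$-cycle $\zeta$ supported on $D_K$.

Restricting $\alpha$ to closed points and taking corestrictions defines a homomorphism
$$\CH_0(Z_K)\rightarrow H^r(K,\Z/m)$$
(see \cite{Mer}). It sends $\delta$ to $\alpha$, and it sends $\zeta$ to $0$ by Lemma \ref{lerestr}. Hence $N\alpha=0$ in $H^r(k(Z),\Z/m)$. The order of $\alpha$ does not change under an extension of algebraically closed base fields, so that $m$ divides $N$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{theoD}]
By \cite[Theorem 1.1]{Sch21}, ${\rm Tor}(X)$ is divisible by every positive integer $m\leq d-\log_2n$, hence by every positive integer $m\leq\lceil n/2\rceil+1$. Theorem \ref{theotor} gives the remaining integers $m\leq d-1$. The last statement follows because ${\rm Tor}(X)$ divides $d!$.
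\end{proof}

\begin{thebibliography}{99}
\bibitem{AM} M. Artin, D. Mumford. Some elementary examples of unirational varieties which are not rational, Proc. London Math. Soc. (3) 25 (1972), 75--95.
\bibitem{BO} S. Bloch, A. Ogus. Gersten's conjecture and the homology of schemes, Ann. Sci. \'Ec. Norm. Sup\'er. (4) 7 (1974), 181--201.
\bibitem{BBPZ} C. B\"ohning, H.-C. Graf von Bothmer, A. Pirutka, Z. Zhang. Stable irrationality of quartic hypersurfaces, arXiv:2611.15702.
\bibitem{CL} A. Chatzistamatiou, M. Levine. Torsion orders of complete intersections, Algebra Number Theory 11 (2017), 1779--1835.
\bibitem{CT95} J.-L. Colliot-Th\'el\`ene. Birational invariants, purity and the Gersten conjecture, Proc. Sympos. Pure Math. 58, Part 1 (1995), 1--64.
\bibitem{CT02} J.-L. Colliot-Th\'el\`ene. Exposant et indice d'alg\`ebres simples centrales non ramifi\'ees, with an appendix by O. Gabber, Enseign. Math. 48 (2002), 127--146.
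\bibitem{CT19} J.-L. Colliot-Th\'el\`ene. Troisi\`eme groupe de cohomologie non ramifi\'ee des hypersurfaces de Fano, Tunis. J. Math. 1 (2019), 47--57.
\bibitem{CTO} J.-L. Colliot-Th\'el\`ene, M. Ojanguren. Vari\'et\'es unirationnelles non rationnelles: au-del\`a de l'exemple d'Artin et Mumford, Invent. Math. 97 (1989), 141--158.
\bibitem{CTP} J.-L. Colliot-Th\'el\`ene, A. Pirutka. Hypersurfaces quartiques de dimension 3: non-rationalit\'e stable, Ann. Sci. \'Ec. Norm. Sup\'er. (4) 49 (2016), 371--397.
\bibitem{CTV} J.-L. Colliot-Th\'el\`ene, C. Voisin. Cohomologie non ramifi\'ee et conjecture de Hodge enti\`ere, Duke Math. J. 161 (2012), 735--801.
\bibitem{FT} L. Fu, Z. Tian. 2-cycles sur les hypersurfaces cubiques de dimension 5, Math. Z. 293 (2019), 661--676.
\bibitem{Fulton} W. Fulton. {\it Intersection Theory}, second edition, Springer, 1998.
\bibitem{Hot} J. Hotchkiss. The rationality problem for hypersurfaces of degree at least five, arXiv:2610.10509.
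\bibitem{LS} J. Lange, S. Schreieder. On the rationality problem for low degree hypersurfaces, arXiv:2409.12834.
\bibitem{Mer} A. Merkurjev. Unramified elements in cycle modules, J. London Math. Soc. (2) 78 (2008), 51--64.
\bibitem{Schoen} C. Schoen. Complex varieties for which the Chow group mod $n$ is not finite, J. Algebraic Geom. 11 (2002), 41--100.
\bibitem{Sch19} S. Schreieder. Stably irrational hypersurfaces of small slopes, J. Amer. Math. Soc. 32 (2019), 1171--1199.
\bibitem{Sch21} S. Schreieder. Torsion orders of Fano hypersurfaces, Algebra Number Theory 15 (2021), 241--270.
\bibitem{Totaro} B. Totaro. Complex varieties with infinite Chow groups modulo 2, Ann. of Math. 183 (2016), 363--375.
\bibitem{Voi12} C. Voisin. Degree 4 unramified cohomology with finite coefficients and torsion codimension 3 cycles, in {\it Geometry and Arithmetic}, Eur. Math. Soc., 2012, 347--368.
\bibitem{Voi15} C. Voisin. Unirational threefolds with no universal codimension 2 cycle, Invent. Math. 201 (2015), 207--237.
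\end{thebibliography}
\end{document}
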